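\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\wt{\widetilde}
\def\sm{\setminus}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}

\title{\bf Shub's Growth Rate Problem on the Two-Sphere \\
and Rokhlin's Signature Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $f$ is a $C^1$ self-map of the two-sphere of degree $d$,
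$|d| \ge 2$, then $f^n$ has at least $(1/12-o(1))|d|^n$ distinct fixed
points. This solves Shub's growth rate problem, and gives a positive answer
for all closed surfaces to the question asked by Shub and Sullivan in 1974.
For even periods we obtain a bound that depends only on the degree and the
period, and needs regularity only near the periodic points.
We view the fixed points of a composite map as the intersection points of
two spheres in $S^2 \times S^2$. Degenerate fixed points give mutually
orthogonal subspaces in the homology of a cyclic branched cover, and
Rokhlin's signature formula shows that a small number of them cannot account
for the whole intersection.
\end{abstract}

\section{Introduction} \label{sec:intro}

How many periodic points does the action of a map on homology force?
Let $f$ be a continuous self-map of a closed manifold and put
\[
N_n(f) := \Card \Fix(f^n) \in \{0,1,2,\dots,\infty\},
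\]
each point being counted once. When this number is finite, the Lefschetz
number of $f^n$ is a sum of local indices,
\begin{equation} \label{eqn:lef}
L(f^n) = \sum_{x \in \Fix(f^n)} \nu_x(f^n).
\end{equation}
For a map of degree $d$ of the two-sphere the left side is $1+d^n$.
A single term on the right may be just as large: the map
$z \mapsto 2z^2/|z|$ of the Riemann sphere has degree two, and its only
periodic points are $0$ and $\infty$.
Shub and Sullivan \cite{SS} found that smoothness rules out this behavior.

\begin{theorem}[\cite{SS}] \label{thm:SS}
A $C^1$ self-map $f$ of a closed manifold with unbounded Lefschetz numbers
$L(f^n)$ has infinitely many periodic points.
\end{theorem}

In the same paper they asked whether, for a smooth map, the exponential
growth rate of $N_n(f)$ is at least that of $|L(f^n)|$.
For a map of $S^2$ of degree $d$ with $|d| \ge 2$, this is the
{\sl growth rate inequality}
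\begin{equation} \label{eqn:rate}
\limsup_{n \to \infty} \frac{1}{n} \log N_n(f) \ge \log |d|.
\end{equation}
The case of degree two is Problem 3 of Shub's ICM address \cite{Shub}.
Pugh and Shub \cite{PS} ask whether there is any $r \ge 1$ such that it holds
for all $C^r$ maps. Accounts of the problem are given in \cite{BH,Xavier}.

Inequality (\ref{eqn:rate}) has been proved under a number of additional
hypotheses. These include the preservation of the latitude foliation
\cite{PS,Mis} or of other foliations \cite{GMN1,GMN2,HMS}, conditions on a
pair of attracting fixed points \cite{HIPRVX}, the isolation of all periodic
orbits as invariant sets \cite{HR}, and the existence of a hyperbolic measure
of large entropy \cite{Yang}. It is also known for certain branched coverings
\cite{IPRX1,IPRX2}. For general maps the lower bounds known to us are of
linear type \cite{BB}, even in class $C^{\infty}$.
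The difficulty is that the proof of Theorem \ref{thm:SS} bounds the indices
of each orbit separately. It leaves open the possibility that for every $n$ a
few new orbits of period $n$, with enormous indices, make up the sum
(\ref{eqn:lef}).

A similar difficulty was overcome by Iwasaki and Uehara \cite{IU} for
area-preserving birational maps of projective surfaces, where it is the
periodic curves that might absorb the Lefschetz number.
They assign local contributions to these curves by S.~Saito's formula.
They then show that curves of different prime periods are disjoint, hence
orthogonal for the intersection form, and use the rank and the signature of
this form to limit them. What remains of the Lefschetz number has to come
from isolated points.
Our argument for smooth maps of $S^2$ resembles this scheme.

We need an intersection form in which a degenerate fixed point
occupies room. Write $f^n = \vp \circ \psi$, where both factors are iterates
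of $f$. The fixed points of $f^n$ are the intersection points of the graph of
$\psi$ and the reflected graph of $\vp$ in $S^2 \times S^2$.
We smooth the union of these two spheres and take a cyclic cover branched
along it. Each fixed point then contributes a subspace of the second homology
of the cover, and different fixed points contribute orthogonal subspaces.
The part played in \cite{IU} by the Hodge index theorem goes to the following
theorem of Rokhlin \cite{Rokhlin} and Hsiang and Szczarba \cite{HS}, whose
terms are explained in Section \ref{sec:rokhlin}.

\begin{theorem}[\cite{Rokhlin,HS}] \label{thm:rokhlin}
Let $F$ be a closed connected oriented surface smoothly embedded in
$S^2 \times S^2$, whose homology class $\xi$ is nonzero and divisible by a
prime power $q$. Let $Y$ be the $q$-fold cyclic cover branched along $F$.
For $a = j/q$ with $0 < j < q$, let $E_a \subset H_2(Y;\C)$ be the
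$e^{2\pi i a}$-eigenspace of the canonical deck transformation, with its
Hermitian intersection form. Then
\begin{equation} \label{eqn:rokhlin}
\dim E_a = 4 - \chi(F), \qquad \sign E_a = -2a(1-a)\, \xi^2 .
\end{equation}
\end{theorem}

The signature in (\ref{eqn:rokhlin}) is quadratic in $a$.
We shall see that the contribution of a fixed point of a $C^1$ map is linear
in $a \in (0,1/2]$, up to an error bounded independently of its index.
So the quadratic term, which has size $|d|^n$, must be a sum of bounded
errors, one for each fixed point. This is the reason why there are many
fixed points.

Signatures of local links have long been used to restrict singular surfaces
in four-manifolds, by Tristram \cite{Tristram}, Viro \cite{Viro} and Gilmer
\cite{Gilmer} among others. Theorem \ref{thm:formula} below is an inequality
of their kind, and we claim no novelty for it. The new steps are to apply it
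to a factorization of $f^n$, and to eliminate the unknown indices by
comparing two eigenspaces.

\section{Main Results} \label{sec:main}

Throughout, $S$ denotes the oriented two-sphere.
Our first theorem solves Shub's problem in class $C^1$.

\begin{theorem} \label{thm:main}
If $f : S \to S$ is a $C^1$ map of degree $d$ with $|d| \ge 2$, then
\[
\liminf_{n \to \infty} \frac{N_n(f)}{|d|^n} \ge \frac{1}{12}.
\]
In particular $(\ref{eqn:rate})$ holds, even with $\liminf$ in place of
$\limsup$.
\end{theorem}

\begin{remark} \label{rem:main}
The order $|d|^n$ is optimal, since $z \mapsto z^d$ has $N_n = d^n+1$ for
$d \ge 2$. We have not tried to optimize the constant $1/12$, and we do not
know whether it can be replaced by $1$.
\end{remark}

For even periods there is a bound which is uniform in $f$ and requires only a
local hypothesis.

\begin{definition} \label{def:tame}
A periodic orbit of a continuous map $f : S \to S$ is {\sl tame} if $f$ is
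injective near each point of the orbit, or if $f$ is $C^1$ near each point
of the orbit.
\end{definition}

\begin{theorem} \label{thm:main2}
Let $f : S \to S$ be a continuous map of degree $d$ and let $m \in \N$.
If the orbit of every fixed point of $f^{2m}$ is tame, then
\[
N_{2m}(f) \ge \frac{(|d|^m-1)^2}{37}.
\]
\end{theorem}

\begin{remark} \label{rem:main2}
In particular a $C^1$ map of degree $d$ has at least $(|d|-1)^2/37$ points of
period one or two, although it may have just one fixed point.
The map $2z^2/|z|$ shows that tameness cannot be omitted.
Theorem \ref{thm:main2} is special to dimension two: on a sphere of dimension
at least three, the number of points of a given period can be made small by a
homotopy to a $C^1$ map, whatever the degree \cite{GJ}.
\end{remark}

Theorem \ref{thm:main2} is a case of a statement about two different maps.

\begin{definition} \label{def:tame2}
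Let $\vp, \psi : S \to S$ be continuous. A fixed point $x$ of
$\vp \circ \psi$, with $y := \psi(x)$, is {\sl tame} if at least one of the
following holds:
\begin{itemize}
\item[(a)] $\vp$ is injective near $y$;
\item[(b)] $\psi$ is $C^1$ near $x$ and $\vp$ is $C^1$ near $y$.
\end{itemize}
\end{definition}

For a prime power $q \ge 4$ we put
\begin{equation} \label{eqn:aq}
a_q := \lfloor q/4 \rfloor / q .
\end{equation}
Then $1/7 \le a_q \le 1/4$, and $a_q \to 1/4$ as $q \to \infty$.

\begin{theorem} \label{thm:main3}
Let $\psi, \vp : S \to S$ be continuous maps of degrees $d$ and $e$ such that
every fixed point of $\vp \circ \psi$ is tame. Let $\ve \in \{\pm1\}$, and
let $q \ge 4$ be a prime power dividing both $d+\ve$ and $e+\ve$. Then
\[
\Card \Fix(\vp \circ \psi) \ge \frac{4}{3}\, a_q^2\, |(d+\ve)(e+\ve)|.
\]
\end{theorem}

On the other closed surfaces the question of Shub and Sullivan is either
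trivial or answered by Nielsen theory, so Theorem \ref{thm:main} completes
the two-dimensional case.

\begin{theorem} \label{thm:main4}
For every $C^1$ self-map $f$ of a closed connected surface there is a
constant $C$ such that $|L(f^n)| \le 13\, N_n(f) + C$ for all $n \in \N$.
\end{theorem}

The paper is arranged as follows.
Section \ref{sec:rokhlin} reviews Theorem \ref{thm:rokhlin} and computes the
local signatures that we need.
Section \ref{sec:config} bounds from below the number of intersection points
in a configuration of spheres.
Section \ref{sec:normal} puts tame fixed points into a normal form.
The four theorems above are proved in Section \ref{sec:periodic}.
Section \ref{sec:example} gives an example in which our signature estimate is
an equality, and which shows that Theorem \ref{thm:main3} has no counterpart
for $q = 3$.

\section{Rokhlin's Signature Formula} \label{sec:rokhlin}

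Put $X := S \times S$. The group $H_2(X;\Z)$ has the basis
$A := [S \times \{\mathrm{pt}\}]$, $B := [\{\mathrm{pt}\} \times S]$, with
$A^2 = B^2 = 0$ and $A \cdot B = 1$.
The signature of a Hermitian form, degenerate or not, is the number of its
positive eigenvalues minus the number of its negative ones.

Let $F$, $\xi$ and $q$ be as in Theorem \ref{thm:rokhlin}.
The group $H_1(X \sm F;\Z)$ is generated by an oriented meridian of $F$, and
its order is the largest integer dividing $\xi$.
Sending the meridian to $1 \in \Z/q$ defines a cyclic cover of $X \sm F$,
which extends to the branched cover $\pi : Y \to X$.
The canonical deck transformation is the one that rotates the normal planes of
$\pi^{-1}(F)$ through the angle $2\pi/q$.

\begin{remark} \label{rem:rokhlin}
Theorem \ref{thm:rokhlin} is often quoted only for $q = 2$ and for odd prime
powers, so we recall why it holds for every prime power $q = p^s$.
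The signature formula follows from the $G$-signature theorem for all $q$;
see \cite[Lemma 2.1]{CG}. The Euler characteristic of the
$e^{2\pi i a}$-eigenspace of $H_*(Y;\C)$ is $\chi(X) - \chi(F)$.
By Poincar\'e duality the dimension formula therefore follows from
$b_1(Y) = 0$.

To see this vanishing, let $G := \pi_1(X \sm F)$, let $Q$ be the largest power
of $p$ dividing $\xi$, and let $K$ be the kernel of $G \to \Z/Q$.
As $H_2(\Z/Q;\Z) = 0$, the five-term exact sequence identifies the
coinvariants of $H_1(K;\Z)$ with the kernel of $H_1(G;\Z) \to \Z/Q$, which is
finite of order prime to $p$. A nonzero finite-dimensional representation of a
$p$-group over $\F_p$ has nonzero coinvariants. Hence $H_1(K;\F_p) = 0$, and so
$H_1(K;\Q) = 0$. The image of $K$ in $\pi_1(Y)$ has finite index, and thus
$b_1(Y) = 0$.
\end{remark}

The local counterpart of Theorem \ref{thm:rokhlin} is the classical
description of a branched cover of the four-ball; see \cite{Viro} or
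\cite[Chap.~XII]{Kauffman}.

\begin{theorem}[\cite{Viro,Kauffman}] \label{thm:viro}
Let $\varSigma \subset \partial D^4$ be a connected Seifert surface of an
oriented link, with Seifert matrix $V$. Push the interior of $\varSigma$ into
$D^4$, and let $W$ be the $q$-fold cyclic cover of $D^4$ branched along the
resulting surface. Let $\omega \neq 1$ be a $q$-th root of unity.
Then the intersection form on the $\omega$-eigenspace of $H_2(W;\C)$ has the
same rank and signature as
\begin{equation} \label{eqn:seifert}
(1-\omega) V + (1-\bar{\omega}) V^{T}.
\end{equation}
\end{theorem}

Other orientation conventions change this signature by a sign independent of
$\omega$, which will not matter.

We apply the theorem to the $(2,2k)$ torus link, $k \ge 1$, oriented as a
closed braid on two strands. It bounds a connected Seifert surface
$\varSigma_k$ made of two discs and $2k$ half-twisted bands, so that
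$\chi(\varSigma_k) = 2-2k$.
Up to sign and transposition, its Seifert matrix is the square matrix of size
$2k-1$ with $1$ on the diagonal, $-1$ just above it and $0$ elsewhere.
Let $H_k(a)$ be the form (\ref{eqn:seifert}) for this matrix and
$\omega = e^{2\pi i a}$, and put
\[
s_k(a) := \sign H_k(a), \qquad c_k(a) := 2k - \rank H_k(a).
\]

\begin{lemma} \label{lem:local}
Let $0 < a \le 1/2$ and $t := 2ka$. Then
\[
(s_k(a),\, c_k(a)) = \left\{
\begin{array}{ll}
(2\lfloor t \rfloor + 1,\ 1) \quad & (\mbox{if $t \notin \Z$}), \\[1mm]
(2t,\ 2) & (\mbox{if $t \in \Z$ and $t < k$}), \\[1mm]
(2t-1,\ 1) & (\mbox{if $t = k$}).
\end{array} \right.
\]
\end{lemma}

\begin{proof}
The Hermitian matrix $H_k(a)$ is tridiagonal. Its diagonal entries equal
$4 \sin^2 \pi a$, and the entries next to the diagonal have modulus
$2 \sin \pi a$. Its eigenvalues are therefore
\[
4 \sin \pi a \left( \sin \pi a + \sin \frac{\pi l}{2k} \right)
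\qquad (l \in \Z, \ |l| \le k-1).
\]
The sine is odd and increasing on $[-\pi/2,\pi/2]$, so the $l$-th eigenvalue
has the sign of $t+l$. Hence $s_k(a) = \sum_{|l| \le k-1} \sgn(t+l)$.
There is one zero eigenvalue if $t$ is an integer less than $k$, and none
otherwise. The three cases follow.
\end{proof}

Thus $s_k(a)$ is within $1$ of the linear function $4ka$.
We use this in the following form, in which the bound does not depend on $k$.

\begin{lemma} \label{lem:linear}
For all $k \ge 1$ and $0 < a \le 1/4$ we have
\[
|s_k(2a) - 2 s_k(a)| + c_k(2a) + 2 c_k(a) \le 6 .
\]
\end{lemma}

\begin{proof}
Put $t := 2ka \le k/2$ and use Lemma \ref{lem:local}.
If $t \in \Z$, the three terms are $0, 2, 4$ when $2t < k$, and $1, 1, 4$ when
$2t = k$. If $t \notin \Z$, then $2s_k(a) = 4\lfloor t \rfloor + 2$, while
$s_k(2a) - 4\lfloor t \rfloor \in \{1,2,3\}$.
In this case the three terms are at most $1, 2, 2$.
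\end{proof}

\section{Configurations of Spheres} \label{sec:config}

This section contains the four-dimensional part of the argument.
No maps occur in it.

\begin{definition} \label{def:standard}
A common point $p$ of two smooth oriented surfaces in $X$ is {\sl standard},
of {\sl order} $k_p = k \ge 1$, if there is a $C^{\infty}$ chart
$(z,w) \in \C^2$ centered at $p$ in which the surfaces are $\{w = z^k\}$ and
$\{w = -z^k\}$. The chart need not preserve the orientation of $X$.
We fix such a chart, and call $p$ {\sl parallel} if the two surfaces induce the
same orientation on the $z$-plane, and {\sl antiparallel} otherwise.

A {\sl configuration} is a family of $r \ge 2$ smoothly embedded oriented
spheres $F_1, \dots, F_r$ in $X$ with connected union, such that no point lies
on three of them and every point lying on two of them is standard.
Its {\sl class} is $\xi := [F_1] + \dots + [F_r]$.
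\end{definition}

A transverse intersection point is standard of order one.
Standard points are isolated, so a configuration has finitely many
intersection points. Our goal is the following bound, in which their orders do
not appear.

\begin{theorem} \label{thm:config}
If a configuration has $N$ intersection points and its class $\xi$ is
divisible by a prime power $q \ge 4$, then
$N \ge \frac{2}{3}\, a_q^2\, |\xi^2|$.
\end{theorem}

We first express the global signature as a sum of local terms with a
controlled error. This will be our substitute for formula (\ref{eqn:lef}).

\begin{theorem} \label{thm:formula}
Consider a configuration whose class $\xi \neq 0$ is divisible by a prime
power $q$. Let $P$ be the set of its parallel points and $N'$ the number of its
antiparallel points. There are signs $\ve_p \in \{\pm1\}$, $p \in P$, such that
for every $a = j/q$ with $0 < a \le 1/2$,
\begin{equation} \label{eqn:formula}
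\Big|\, 2a(1-a)\, \xi^2 - \sum_{p \in P} \ve_p\, s_{k_p}(a) \Big|
\le 2N' + \sum_{p \in P} c_{k_p}(a).
\end{equation}
\end{theorem}

\begin{proof}
Around each intersection point $p$ take a small closed round ball $D_p$ in its
chart, so that these balls are disjoint and each meets only two of the spheres.
Write $k = k_p$. The two spheres meet $D_p$ in two discs, and meet
$\partial D_p$ in the circles $\{(z, \pm z^k) : |z| = \rho\}$ for some
$\rho > 0$. These circles form a $(2,2k)$ torus link, which we orient as the
boundary of the two discs.
If $p$ is parallel, this oriented link bounds the Seifert surface
$\varSigma_k$. If $p$ is antiparallel, it is the oriented boundary of the
annulus
\[
\{\, (z, e^{i\theta} z^k) : |z| = \rho, \ 0 \le \theta \le \pi \,\}
\subset \partial D_p .
\]
In either case remove the two discs and insert this Seifert surface, with its
interior pushed into $D_p$.

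After rounding corners we obtain a closed oriented surface $F$ smoothly
embedded in $X$. Its class is $\xi$, because the changes take place in balls.
It is connected, because the configuration and the inserted surfaces are.
Its Euler characteristic is
\[
\chi(F) = 2r - 2N' - \sum_{p \in P} 2k_p .
\]
Let $\pi : Y \to X$ be the $q$-fold cyclic cover branched along $F$.
Since $r \ge 2$, Theorem \ref{thm:rokhlin} gives
\begin{equation} \label{eqn:dim}
\dim E_a \le 2N' + \sum_{p \in P} 2k_p .
\end{equation}

For $p \in P$, the manifold $W_p := \pi^{-1}(D_p)$ is the cover of
Theorem \ref{thm:viro} for $\varSigma_{k_p}$, up to orientation.
Hence the $e^{2\pi i a}$-eigenspace of $H_2(W_p;\C)$ contains a nondegenerate
subspace $U_p$ with
\[
\dim U_p = 2k_p - c_{k_p}(a), \qquad \sign U_p = -\ve_p\, s_{k_p}(a),
\]
where the sign $\ve_p$ depends on orientations but not on $a$.
The inclusions $W_p \subset Y$ commute with the deck transformation and
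preserve intersection numbers, and the $W_p$ are pairwise disjoint.
So they induce a form-preserving linear map from the orthogonal sum
$U := \bigoplus_{p \in P} U_p$ to $E_a$.
As $U$ is nondegenerate, this map is injective and
$E_a = U \oplus U^{\perp}$. Consequently
\[
|\sign E_a - \sign U| = |\sign U^{\perp}| \le \dim E_a - \dim U .
\]
Substituting (\ref{eqn:rokhlin}) and (\ref{eqn:dim}) gives
(\ref{eqn:formula}).
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:config}$]
We may assume $\xi \neq 0$. Put $a := a_q$. Both $a$ and $2a$ are multiples of
$1/q$ lying in $(0,1/2]$. Let $R(a)$ denote the expression inside the absolute
value in (\ref{eqn:formula}). Since $4a(1-a) - 4a(1-2a) = 4a^2$, we have
\[
4a^2 \xi^2 = 2R(a) - R(2a)
+ \sum_{p \in P} \ve_p \big( 2 s_{k_p}(a) - s_{k_p}(2a) \big).
\]
Theorem \ref{thm:formula} and Lemma \ref{lem:linear} now give
\begin{align*}
4a^2 |\xi^2|
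&\le 6N' + \sum_{p \in P}
\big( 2c_{k_p}(a) + c_{k_p}(2a) + |s_{k_p}(2a) - 2 s_{k_p}(a)| \big) \\
&\le 6N' + 6 \Card P = 6N . \qedhere
\end{align*}
\end{proof}

\section{Tame Fixed Points} \label{sec:normal}

For continuous maps $\psi, \vp : S \to S$ put
\[
\varGamma_{\psi} := \{ (x,\psi(x)) : x \in S \}, \qquad
\varGamma'_{\vp} := \{ (\vp(y),y) : y \in S \}, \qquad
Z(\vp,\psi) := \varGamma_{\psi} \cap \varGamma'_{\vp}.
\]
The first projection maps $Z(\vp,\psi)$ bijectively onto
$\Fix(\vp \circ \psi)$, and the second maps it bijectively onto
$\Fix(\psi \circ \vp)$. With the orientations given by $x$ and $y$,
\begin{equation} \label{eqn:class}
[\varGamma_{\psi}] = A + (\deg \psi) B, \qquad
[\varGamma'_{\vp}] = (\deg \vp) A + B .
\end{equation}

We show that tame fixed points can be made standard without increasing their
number. The points $y_i$ in the statement are needed only for
Theorem \ref{thm:main}, and $j = 0$ is allowed.

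\begin{proposition} \label{prop:normal}
Suppose that $\Fix(\vp \circ \psi)$ is finite and consists of tame points.
Let $y_1, \dots, y_j \in S \sm \Fix(\psi \circ \vp)$ be such that $\psi$ is a
local $C^1$ diffeomorphism at each point of each $\psi^{-1}(y_i)$.
Then there are $C^{\infty}$ maps $\wt{\vp}$, $\wt{\psi}$, homotopic to $\vp$,
$\psi$, with the following properties.
\begin{enumerate}
\item $\Card Z(\wt{\vp},\wt{\psi}) \le \Card Z(\vp,\psi)$, and every point of
$Z(\wt{\vp},\wt{\psi})$ is standard.
\item Each $y_i$ is a regular value of $\wt{\psi}$, has as many preimages
under $\wt{\psi}$ as under $\psi$, and is not fixed by
$\wt{\psi} \circ \wt{\vp}$.
\end{enumerate}
\end{proposition}

We treat the points of $Z := Z(\vp,\psi)$ one at a time.
Fix $p = (x_0,y_0) \in Z$, and take smooth complex coordinates $x$ and $y$
centered at $x_0$ and $y_0$.
By a {\sl modification at $p$} we mean an arbitrarily small uniform
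perturbation of $(\vp,\psi)$ which leaves both graphs unchanged near the other
points of $Z$, and leaves $\psi$ unchanged near the sets $\psi^{-1}(y_i)$.
By compactness, a modification creates no new preimages of the $y_i$, and any
new intersection points lie in a prescribed neighborhood of $p$.
It also preserves the homotopy classes and the tameness of the other points.

\begin{lemma} \label{lem:injective}
If $\vp$ is injective near $y_0$, there is a modification at $p$ which creates
no new intersection point, and which either removes $p$ or makes it a standard
point near which both maps are $C^{\infty}$.
\end{lemma}

\begin{proof}
By invariance of domain, $\vp$ maps an open coordinate neighborhood $\varOmega$
of $y_0$ homeomorphically onto a neighborhood of $x_0$. Let $h$ be the inverse.
Take a closed coordinate disc $\varDelta_0 \subset \vp(\varOmega)$ centered at
$0$ such that $\psi(\varDelta_0) \subset \varOmega$ and
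$Z \cap (\varDelta_0 \times \varOmega) = \{p\}$.
In $\varDelta_0 \times \varOmega$ the two surfaces are the graphs of $\psi$ and
$h$ over $\varDelta_0$, and $\delta := \psi - h$ vanishes only at $0$.
Let $k$ be the winding number of $\delta$ along a circle around $0$.

Let $\varDelta$ be a smaller concentric closed disc.
By the Schoenflies theorem there is a homeomorphism
$\wt{h} : \varDelta \to h(\varDelta)$ which equals $h$ on $\partial \varDelta$
and is real linear near $0$. Loops in $\C \sm \{0\}$ with the same winding
number are homotopic, so there is also a continuous map
$\wt{\delta} : \varDelta \to \C$ such that:
\begin{itemize}
\item $\wt{\delta} = \delta$ on $\partial \varDelta$, and
$0 < |\wt{\delta}| \le \max_{\varDelta} |\delta|$ on $\varDelta \sm \{0\}$;
\item near $0$, $\wt{\delta}$ equals $c\,x^k$, $c\,\bar{x}^{|k|}$ or $c$,
according as $k > 0$, $k < 0$ or $k = 0$, where $c > 0$ is a constant.
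\end{itemize}
Replace $\vp$ by $\wt{h}^{-1}$ on $h(\varDelta)$, and $\psi$ by
$\wt{h} + \wt{\delta}$ on $\varDelta$. These changes tend uniformly to zero as
$\varDelta$ shrinks, so they give a modification at $p$.

The intersection points in $\varDelta_0 \times \varOmega$ now correspond to the
zeros of $\wt{\delta}$. There is none if $k = 0$. Otherwise $p$ is the only one.
It is standard of order $|k|$ in the chart given by $z = x$ or $z = \bar{x}$,
according to the sign of $k$, and $w = 2c^{-1}(y - \wt{h}(x)) - z^{|k|}$.
\end{proof}

\begin{lemma} \label{lem:critical}
Suppose that $\psi$ is $C^1$ near $x_0$, that $\vp$ is $C^1$ near $y_0$, and
that $D\vp(y_0)$ is singular. Then there is a modification at $p$ which creates
no new intersection point, and which either removes $p$ or makes it a
transverse point near which both maps are $C^1$.
\end{lemma}

\begin{proof}
The $C^1$ map $v(x) := x - \vp(\psi(x))$ has an isolated zero at $0$.
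Since $D\vp(y_0)$ is singular, $Dv(0) \neq 0$.
If $Dv(0)$ is invertible, the graphs are already transverse at $p$.
So assume that it has rank one. In a suitable real basis $e_1, e_2$ of $\C$ we
have $v = v_1 e_1 + v_2 e_2$ with $dv_1(0) \neq 0$ and $dv_2(0) = 0$.

In a small neighborhood of $0$ the set $\gamma := \{v_1 = 0\}$ is a $C^1$ arc,
and $v_2$ has no zero on $\gamma \sm \{0\}$. Let $\ell$ be a real linear
function which is a regular parameter on $\gamma$. Let $\beta \ge 0$ be a
smooth function, compactly supported in this neighborhood and equal to $1$ near
$0$. Put $u := \pm\beta$ if $v_2|_{\gamma}$ does not change sign at $0$, and
$u := \pm\beta\ell$ if it does, with the sign chosen so that $u v_2 \ge 0$ on
$\gamma$. For $\eta > 0$ the map $\wt{v} := v + \eta u e_2$ has no zero in the
first case. In the second case its only zero is $0$, and $D\wt{v}(0)$ is
invertible.

For small $\eta$, the map $T(x) := x + \eta u(x) e_2$, extended by the
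identity, is a diffeomorphism of $S$. Replace $\vp$ by $T^{-1} \circ \vp$.
This is a modification at $p$, since the support of $T$ contains no other fixed
point of $\vp \circ \psi$. The new fixed point equation is
$T(x) = \vp(\psi(x))$. Off the support of $T$ it is the old equation, and in
our neighborhood it reads $\wt{v}(x) = 0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{prop:normal}$]
By the inverse function theorem, each tame point satisfies the hypothesis of
Lemma \ref{lem:injective} or of Lemma \ref{lem:critical}.
Apply these lemmas to the points of $Z$ in turn.
Each remaining intersection point is then either standard with both maps
$C^{\infty}$ near it, or transverse with both maps $C^1$ near it.

Now approximate the two maps uniformly by $C^{\infty}$ maps $\wt{\vp}$,
$\wt{\psi}$. Leave them unchanged near the points of the first kind.
Make the approximation $C^1$-close near the points of the second kind and, for
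$\psi$, near the finite sets $\psi^{-1}(y_i)$.
If the approximation is close enough, each transverse point is replaced by
exactly one transverse point nearby, and each preimage of $y_i$ by exactly one
regular preimage. By compactness no other intersection points or preimages
appear. This gives (1) and (2).
\end{proof}

\section{Growth of Periodic Points} \label{sec:periodic}

We now combine Theorem \ref{thm:config} with Proposition \ref{prop:normal}.
All the lower bounds are trivial when the fixed point set in question is
infinite, so we assume it to be finite.

\begin{proof}[Proof of Theorem $\ref{thm:main3}$]
Apply Proposition \ref{prop:normal} with $j = 0$.
By (\ref{eqn:class}), the smooth spheres $\varGamma_{\wt{\psi}}$ and
$\varGamma'_{\wt{\vp}}$ have intersection number $1+de$.
This is congruent to $2$ modulo $q$, hence nonzero, so they meet and form a
configuration. Reverse the orientation of the second sphere if $\ve = -1$.
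The class of the configuration is then
\[
\xi = \ve (e+\ve) A + (d+\ve) B .
\]
It is divisible by $q$, and $|\xi^2| = 2|(d+\ve)(e+\ve)|$.
There are at most $\Card \Fix(\vp \circ \psi)$ intersection points, so
Theorem \ref{thm:config} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:main2}$]
Put $D := d^m$. As $L(f^{2m}) = 1 + D^2 \neq 0$, we have $N_{2m}(f) \ge 1$,
which is enough if $|D| \le 2$.
If $|D| \ge 3$, the numbers $|D|-1$ and $|D|+1$ cannot both divide $6$.
So $D+\ve$ has a prime power divisor $q \ge 4$ for some $\ve \in \{\pm1\}$.
Take $\vp = \psi = f^m$. Every fixed point of $\vp \circ \psi$ is tame in the
sense of Definition \ref{def:tame2}, and Theorem \ref{thm:main3} yields
\[
N_{2m}(f) \ge \frac{4}{3} \cdot \frac{1}{49}\, (D+\ve)^2
\ge \frac{(|D|-1)^2}{37}. \qedhere
\]
\end{proof}

Inequality (\ref{eqn:rate}) follows already from Theorem \ref{thm:main2}.
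To reach all periods we keep the factor $\psi$ fixed, and arrange divisibility
by adding a bounded number of horizontal spheres to the configuration.

\begin{lemma} \label{lem:all}
Let $f : S \to S$ be a $C^1$ map of degree $d$ with $|d| \ge 2$, and let
$q \ge 5$ be a prime not dividing $d$. There is a constant $C = C(f,q)$ such
that
\[
N_n(f) \ge \frac{4}{3}\, a_q^2\, (1 - d^{\,1-q})\, |d|^n - C
\qquad (n \ge q).
\]
\end{lemma}

\begin{proof}
Put $\psi := f^{q-1}$. Its degree $D := d^{\,q-1}$ is positive, and
$D \equiv 1 \pmod{q}$ by Fermat's theorem.
Sard's theorem holds for $C^1$ maps between manifolds of equal dimension, so
$\psi$ has a regular value. By compactness there is an open disc
$\varOmega \subset S$ of regular values, all with the same finite number $M$ of
preimages. Neither $\varOmega$ nor $M$ depends on $n$.

Let $n \ge q$, and put $\vp := f^{n-q+1}$ and $e := \deg \vp$.
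Choose $j \in \{0,\dots,q-1\}$ with $j \equiv e-1 \pmod{q}$, and distinct
points $y_1, \dots, y_j \in \varOmega \sm \Fix(f^n)$.
Let $\wt{\vp}$, $\wt{\psi}$ be given by Proposition \ref{prop:normal}, and
consider the oriented spheres
\[
\varGamma_{\wt{\psi}}, \qquad -\varGamma'_{\wt{\vp}}, \qquad
S \times \{y_1\}, \quad \dots, \quad S \times \{y_j\}.
\]
The first two meet, since $1 + De \neq 0$.
Each $S \times \{y_i\}$ meets the first transversely in $M$ points, and the
second transversely in one point. There is no triple point, because $y_i$ is
not fixed by $\wt{\psi} \circ \wt{\vp}$.
So we have a configuration with at most $N_n(f) + q(M+1)$ intersection points.
By (\ref{eqn:class}) its class is
\[
\xi = (1-e+j) A + (D-1) B ,
\]
which is divisible by $q$ and satisfies $|\xi^2| \ge 2(D-1)(|e|-q)$.
Theorem \ref{thm:config} gives
\[
N_n(f) + q(M+1) \ge \frac{4}{3}\, a_q^2\, (D-1)(|e|-q).
\]
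Since $|e| = |d|^n/D$, this is the required estimate.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
By Lemma \ref{lem:all}, the lower limit of $N_n(f)/|d|^n$ is at least
$\frac{4}{3} a_q^2 (1-d^{\,1-q})$ for every large prime $q$.
This quantity tends to $1/12$ as $q \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:main4}$]
On the sphere $L(f^n) = 1 + d^n$. This is bounded if $|d| \le 1$, and otherwise
Theorem \ref{thm:main} applies. On the projective plane $L(f^n) = 1$.
For the other surfaces we use the Nielsen number $\mathcal{N}(g)$ of a
continuous self-map $g$, which is a lower bound for $\Card \Fix(g)$.
On a compact solvmanifold, in particular on the torus and the Klein bottle,
one has $|L(g)| \le \mathcal{N}(g)$ by \cite{McCord}.
On a compact connected surface of Euler characteristic $\chi < 0$, one has
$|L(g) - \chi| \le \mathcal{N}(g) - \chi$ by \cite{Jiang}.
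It remains to take $g = f^n$.
\end{proof}

\section{An Example} \label{sec:example}

The proof of Theorem \ref{thm:config} needs two values of $a$ in $(0,1/2]$,
which is why we assumed $q \ge 4$. We close with a family of composites for
which $q = 3$, and in which one fixed point does carry the whole Lefschetz
number.

Let $e \in \N$ and $k := 2e+1$. On the Riemann sphere consider the rational
function
\[
g(x) := x\, \frac{(1+x)^k + (1-x)^k}{(1+x)^k - (1-x)^k}.
\]
It is even, and after cancelling the factor $x$ we see that its degree is at
most $2e$. Moreover
\[
g(x) - x = \frac{2x(1-x)^k}{(1+x)^k - (1-x)^k}
\]
vanishes to order $2e+1$ at $x = 1$. A rational map $g \neq \mathrm{id}$ has
$\deg g + 1$ fixed points counted with multiplicity. Hence $\deg g = 2e$, and
$x = 1$ is the only fixed point of $g$.
Since $g$ is even, we can write $g = \vp \circ \psi$ with $\psi(x) = x^2$ and
$\vp$ rational of degree $e$.

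The holomorphic spheres $\varGamma_{\psi}$ and $\varGamma'_{\vp}$ thus form a
configuration with a single intersection point, which is parallel and of order
$k$. Its class is $\xi = (e+1)A + 3B$.
Now take $e = 3m-1$ with $m \in \N$. Then $\xi$ is divisible by $3$, and
$\xi^2 = 18m$ is arbitrarily large. So Theorems \ref{thm:main3} and
\ref{thm:config} fail for $q = 3$, whatever positive constant is used in place
of $a_q$.

Theorem \ref{thm:formula} does apply, with the single value $a = 1/3$.
Here $2ka = 4m - 2/3$, and Lemma \ref{lem:local} gives
\[
2a(1-a)\, \xi^2 = 8m, \qquad s_k(1/3) = 8m-1, \qquad c_k(1/3) = 1 .
\]
Thus (\ref{eqn:formula}) reads $|8m - (8m-1)| \le 1$, and is an equality for
every $m$.

\begin{thebibliography}{99}

\bibitem{BB} I.~K.~Babenko and S.~A.~Bogatyi,
{\it The behavior of the index of periodic points under iterations of a
mapping}, Math. USSR-Izv. {\bf 38} (1992), 1--26.

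\bibitem{BH} H.~Barge and L.~Hern\'andez-Corbato,
{\it On the growth rate inequality for self-maps of the sphere},
arXiv:2301.08543.

\bibitem{CG} A.~J.~Casson and C.~McA.~Gordon,
{\it On slice knots in dimension three},
Proc. Sympos. Pure Math. {\bf 32}, Part 2, Amer. Math. Soc., 1978, 39--53.

\bibitem{Gilmer} P.~M.~Gilmer,
{\it Configurations of surfaces in $4$-manifolds},
Trans. Amer. Math. Soc. {\bf 264} (1981), 353--380.

\bibitem{GJ} G.~Graff and J.~Jezierski,
{\it On the growth of the number of periodic points for smooth self-maps of a
compact manifold}, Proc. Amer. Math. Soc. {\bf 135} (2007), 3249--3254.

\bibitem{GMN1} G.~Graff, M.~Misiurewicz and P.~Nowak-Przygodzki,
{\it Shub's conjecture for smooth longitudinal maps of $S^m$},
J. Difference Equ. Appl. {\bf 24} (2018).

\bibitem{GMN2} G.~Graff, M.~Misiurewicz and P.~Nowak-Przygodzki,
{\it Periodic points for sphere maps preserving monopole foliations},
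Qual. Theory Dyn. Syst. {\bf 18} (2019), 533--546.

\bibitem{HMS} L.~Hern\'andez-Corbato, A.~Moreno-Becerra and
J.~J.~S\'anchez-Gabites,
{\it Growth rate of periodic points on closed foliated surfaces},
arXiv:2611.35312.

\bibitem{HR} L.~Hern\'andez-Corbato and F.~R.~Ruiz del Portal,
{\it Fixed point indices of planar continuous maps},
Discrete Contin. Dyn. Syst. {\bf 35} (2015), 2979--2995.

\bibitem{HIPRVX} G.~Honorato, J.~Iglesias, A.~Portela, A.~Rovella,
F.~Valenzuela and J.~Xavier,
{\it On the growth rate inequality for periodic points in the two sphere},
J. Difference Equ. Appl. {\bf 25} (2019); arXiv:1707.06144.

\bibitem{HS} W.-C.~Hsiang and R.~H.~Szczarba,
{\it On embedding surfaces in four-manifolds},
Proc. Sympos. Pure Math. {\bf 22}, Amer. Math. Soc., 1971, 97--103.

\bibitem{IPRX1} J.~Iglesias, A.~Portela, A.~Rovella and J.~Xavier,
{\it Sphere branched coverings and the growth rate inequality},
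arXiv:1612.02356.

\bibitem{IPRX2} J.~Iglesias, A.~Portela, A.~Rovella and J.~Xavier,
{\it The growth rate inequality for Thurston maps with non hyperbolic
orbifolds}, arXiv:2211.03571.

\bibitem{IU} K.~Iwasaki and T.~Uehara,
{\it Area-preserving surface dynamics and S.~Saito's fixed point formula},
arXiv:0710.0706.

\bibitem{Jiang} B.~Jiang,
{\it Bounds for fixed points on surfaces},
Math. Ann. {\bf 311} (1998), 467--479.

\bibitem{Kauffman} L.~H.~Kauffman,
{\it On Knots}, Ann. of Math. Studies {\bf 115}, Princeton Univ. Press, 1987.

\bibitem{McCord} C.~K.~McCord,
{\it Nielsen numbers and Lefschetz numbers on solvmanifolds},
Pacific J. Math. {\bf 147} (1991), 153--164.

\bibitem{Mis} M.~Misiurewicz,
{\it Periodic points of latitudinal sphere maps},
J. Fixed Point Theory Appl. {\bf 16} (2014).

\bibitem{PS} C.~Pugh and M.~Shub,
{\it Periodic points on the $2$-sphere},
Discrete Contin. Dyn. Syst. {\bf 34} (2014); arXiv:1210.3717.

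\bibitem{Rokhlin} V.~A.~Rokhlin,
{\it Two-dimensional submanifolds of four-dimensional manifolds},
Funct. Anal. Appl. {\bf 5} (1971), 39--48.

\bibitem{Shub} M.~Shub,
{\it All, most, some differentiable dynamical systems},
Proc. International Congress of Mathematicians (Madrid, 2006), Vol.~III,
Eur. Math. Soc., 2006, 99--120.

\bibitem{SS} M.~Shub and D.~Sullivan,
{\it A remark on the Lefschetz fixed point formula for differentiable maps},
Topology {\bf 13} (1974), 189--191.

\bibitem{Tristram} A.~G.~Tristram,
{\it Some cobordism invariants for links},
Proc. Cambridge Philos. Soc. {\bf 66} (1969), 251--264.

\bibitem{Viro} O.~Ya.~Viro,
{\it Branched coverings of manifolds with boundary and link invariants I},
Math. USSR-Izv. {\bf 7} (1973), 1239--1256.

\bibitem{Xavier} J.~Xavier,
{\it A survey on the growth rate inequality for sphere endomorphisms},
arXiv:2512.19430.

\bibitem{Yang} Y.~Yang,
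{\it Horseshoes for $C^{1+\alpha}$ mappings with hyperbolic measures},
arXiv:1411.6949.

\end{thebibliography}
\end{document}
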